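\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{con}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{examp}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\wt}{\widetilde}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\bd}{\preccurlyeq}

\begin{document}

\title[Toric manifolds up to twisting]{Projective toric manifolds up to twisting and small Delzant polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The projective toric manifolds of given dimension and Picard number are shown to form finitely many linear families, which can be computed. It follows that every Delzant polytope is combinatorially equivalent to one whose size is bounded in terms of the number of facets. Ewald's question, which simple polytopes have a Delzant realization, is therefore decidable, and in each fixed dimension it lies in NP.
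\end{abstract}

\maketitle

\section{Introduction}

Two classification problems are considered here. The first is about toric varieties and the second is about face lattices.

Let $X$ be a projective toric manifold of dimension $n$ whose fan has $m$ rays, so that its Picard number is $m-n$. Already for $n=2$ and $m=4$ there are infinitely many such manifolds, the Hirzebruch surfaces, but they differ only in a twisting parameter. Lists with integer parameters were found for $m=n+2$ by Kleinschmidt \cite{Kl}, for $m=n+3$ by Batyrev \cite{Ba}, and for $m=n+4$ by Choi, Jang and Vall\'ee \cite{CJV}. For any fixed Picard number, Choi and Park \cite{CP} proved that the underlying simplicial complexes arise from finitely many by wedge operations. This does not control the vectors spanning the rays.

\begin{problem}\label{q1}
Describe the $n$-dimensional projective toric manifolds with $m$ rays, for arbitrary $n$ and $m$.
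\end{problem}

Write the primitive generators of the rays as the columns of an $n\times m$ matrix. In \S\ref{twists} we attach to each projective toric manifold, with matrix rows $u_1,\dots,u_n$, rational subspaces $L_1\supset\dots\supset L_n$ of $\R^m$ spanned by nef divisors. Every matrix with rows
$$u_1+\delta_1,\ \dots,\ u_n+\delta_n,\qquad \delta_i\in L_i\cap\Z^m,$$
again defines a projective toric manifold, with the same underlying complex. We call these manifolds a \emph{linear family}. In \S\ref{class} we prove that there is an absolute constant $C$ with the following property.

\begin{itemize}
\item \emph{Every $n$-dimensional projective toric manifold with $m$ rays is isomorphic to a member of the linear family of one whose matrix has entries of absolute value at most $2^{m^{Cn}}$.}
\end{itemize}

So Problem \ref{q1} is answered by a finite, computable list of families, in which the parameters range freely over lattices.

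\vspace{.1in}

A lattice polytope is \emph{Delzant}, or smooth, if at each vertex the primitive edge vectors form a lattice basis. The following question was posed by Ewald in 1986, see \cite[Question 1.2]{HH}.

\begin{problem}\label{q2}
Which face lattices of simple polytopes are realized by Delzant polytopes?
\end{problem}

All simple $n$-polytopes with at most $n+2$ facets are realized \cite{Kl}. The duals of the cyclic $4$-polytopes with at least seven vertices are not \cite{GKS}. The classifications quoted above cover $m\le n+4$. In dimension three there must be a triangular or quadrilateral face \cite{De,Ay}, and Haase and Huang \cite{HH} have realized all types with at most nine facets.

The realizable types can be enumerated by running through all lattice polytopes. The difficulty is to know when to give up on a given type. One has to solve a system of determinantal equations in integer unknowns, and such systems come with no a priori bound on the smallest solution. For comparison, deciding whether an arbitrary face lattice is realized by some lattice polytope is equivalent to Hilbert's tenth problem over $\Q$, see \cite{St}. In \S\ref{poly} we prove the following, after enlarging $C$.

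\begin{itemize}
\item \emph{A simple $n$-polytope with $m$ facets has a Delzant realization if and only if it has one inside the cube $[-B,B]^n$, where $B=2^{m^{Cn}}$.}
\item \emph{Problem \ref{q2} is decidable, by one algorithm for all dimensions. For each fixed $n$ it lies in NP.}
\end{itemize}

We know of no earlier decision procedure in any dimension $n\ge4$. The answer is a finite criterion, not a list of forbidden subcomplexes.

\vspace{.1in}

Both problems are solved by adjunction. Moving all facets of a Delzant polytope inwards at unit speed produces relations among the rays with bounded coefficients, and ends in a fibration by simplices. Repeating this on the base gives a flag of sublattices. Convexity then shows that, up to a bounded error, the rays differ from a bounded configuration only by twists along this flag which come from nef divisors. Such twists can be undone without losing projectivity.

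\section{Projective toric manifolds with a given number of rays}\label{toric}

For toric varieties we refer to \cite{Oda}. Throughout, $\Sigma$ is a complete regular (that is, unimodular) fan in $\R^n$, $n\geq1$, with lattice $\Z^n$ and standard basis $f_1,\dots,f_n$. Its primitive ray generators $v_1,\dots,v_m$ are the columns of a matrix $V$, whose rows are $u_1,\dots,u_n\in\Z^m$. The subsets of $\{1,\dots,m\}$ that span cones of $\Sigma$ form a simplicial complex $K$, and $\sigma$ denotes a maximal face of $K$ unless stated otherwise.

Let $e_1,\dots,e_m$ be the standard basis of $\R^m$. We write $\R^S$ for the span of the $e_j$ with $j\in S$, and $|\cdot|$ for the maximum norm. For $x\in\R^n$, let $x^\sigma$ be the unique vector of $\R^\sigma$ with $Vx^\sigma=x$.

A vector $\delta\in\R^m$ defines a function $\wt\delta$ on $\R^n$ which is linear on each cone and has $\wt\delta(v_j)=\delta_j$. On the cone of $\sigma$ it is $x\mapsto\delta\cdot x^\sigma$. The row space of $V$ corresponds to the linear functions, and $\wt u_i$ is the $i$-th coordinate. We call $\delta$ \emph{convex} if $\wt\delta$ is convex. This holds if and only if
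\begin{equation}\label{convex}
\delta\cdot v_j^{\sigma}\le\delta_j\qquad\text{for all $\sigma$ and all } j\notin\sigma ,
\end{equation}
and then $\wt\delta$ is the maximum of its linear pieces. We call $\delta$ \emph{strictly convex} if all these inequalities are strict, that is, if $\delta$ is interior to the cone of convex vectors. Integral convex and strictly convex vectors are the invariant nef and ample divisors. The fan is \emph{projective} if a strictly convex $\psi$ exists. In that case
$$P_\psi=\{p\in(\R^n)^*:\ \langle p,v_j\rangle\le\psi_j\text{ for all }j\}$$
is a simple polytope. The inequalities that are tight at any one of its points form a face of $K$, and its vertices correspond to the maximal faces. Finally, $\delta$ is \emph{invariant under} $y\in\R^n$ if $\wt\delta$ is constant on every line parallel to $y$.

For $h\ge2$ we write $A\bd h$ if $A\le h^{m^c}$ for an absolute constant $c$. Since $m\ge2$, this relation is transitive, and it is stable under sums and products of up to $2m$ terms. For instance $2^m\bd h$ and $(2m)!\,h^{2m}\bd h$.

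The first lemma collects standard estimates from linear programming. Parts (i) and (ii) follow from Cramer's rule, see \cite[\S10.1--10.2]{Sch}. Part (iii) is Hoffman's error bound, in the form \cite[Theorem 10.5]{Sch}.

\begin{lemma}\label{lp}
Let $A$ be an integer matrix with at most $2m$ columns, any number of rows, and entries of absolute value at most $h$, where $h\ge 2$.
\begin{enumerate}
\item[(i)] The cone $\{x: Ax\le0\}$ is generated by integer vectors of norm $\bd h$.
\item[(ii)] If $b$ is integral and $|b|\le h$, then each minimal nonempty face of $\{x:Ax\le b\}$ contains a point $x/d$, with $x$ integral, $d$ a positive integer, and $|x|,d\bd h$.
\item[(iii)] If all entries of $Ax$ are at most $r$, where $r>0$, then there is $x'$ with $Ax'\le0$ and $|x-x'|/r\bd h$.
\end{enumerate}
\end{lemma}

Equations are covered by writing them as pairs of inequalities.

\subsection{Twists}\label{twists}

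The following operation generalizes the passage from a product to a toric fibre bundle \cite[\S1.7]{Oda}. Piecewise linear maps of the same shape appear as mutations in \cite{ACGK}.

\begin{definition}
Let $y\in\Z^n$ be nonzero and let $\delta\in\Z^m$. Suppose that there is $\eta\in\R^m$ such that $\eta+\delta$ and $\eta-\delta$ are convex and invariant under $y$. The \emph{twist} by $\delta$ in the direction $y$ is the map
$$\Phi(x)=x+\wt\delta(x)\,y .$$
\end{definition}

\begin{lemma}\label{twist}
Let $\Phi$ be a twist.
\begin{enumerate}
\item[(i)] $\Phi(\Sigma)$ is a complete regular fan with complex $K$ and ray generators $v_j+\delta_jy$.
\item[(ii)] A vector of $\R^m$ that is invariant under $y$ for one of the two fans defines the same function on both.
\item[(iii)] If $\psi$ is strictly convex for $\Sigma$, then $\psi+\kappa\eta$ is strictly convex for $\Phi(\Sigma)$ for all large $\kappa$.
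\end{enumerate}
\end{lemma}

\begin{proof}
Both $\delta$ and $\eta$ are invariant under $y$. So $\Phi$ is a homeomorphism, with inverse $x\mapsto x-\wt\delta(x)y$. On a maximal cone, $\wt\delta$ is a linear function that vanishes on $y$, and it is integral because the cone is regular. Hence $\Phi$ agrees there with an element of $\mathrm{SL}_n(\Z)$. This proves (i).

A vector $\varphi$ defines the function $\wt\varphi\circ\Phi^{-1}$ on $\Phi(\Sigma)$, which gives (ii).

Let $\varphi$ be convex for $\Sigma$, with linear pieces $\varphi_\sigma$. The function defined by $\varphi+\kappa\eta$ on $\Phi(\Sigma)$ is
$$\wt\varphi\bigl(x-\wt\delta(x)y\bigr)+\kappa\wt\eta(x)=\max_\sigma\Bigl(\varphi_\sigma(x)+\kappa\wt\eta(x)-\varphi_\sigma(y)\wt\delta(x)\Bigr).$$
If $\kappa\ge|\varphi_\sigma(y)|$, then $\kappa\eta-\varphi_\sigma(y)\delta$ is a nonnegative combination of $\eta+\delta$ and $\eta-\delta$. So for large $\kappa$ the right side is a maximum of convex functions. The same $\kappa$ serves for all $\varphi$ in a neighbourhood of $\psi$. Thus $\psi+\kappa\eta$ is interior to the cone of convex vectors of $\Phi(\Sigma)$.
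\end{proof}

\begin{definition}
Let $\Sigma$ be projective. Let $L_i(\Sigma)\subset\R^m$ be the span of the convex vectors that are invariant under $f_1,\dots,f_i$. The \emph{linear family} of $\Sigma$ consists of the matrices with rows
$$u_i+\delta_i,\qquad \delta_i\in L_i(\Sigma)\cap\Z^m\qquad(i=1,\dots,n),$$
each taken with the complex $K$.
\end{definition}

\begin{proposition}\label{family}
Every member of the linear family of $\Sigma$ is a projective regular fan.
\end{proposition}

\begin{proof}
Write $\delta_i=\eta'-\eta''$, with $\eta'$ and $\eta''$ convex and invariant under $f_1,\dots,f_i$. Taking $\eta=\eta'+\eta''$, we see that adding $\delta_i$ to the $i$-th row is a twist in the direction $f_i$. By Lemma \ref{twist}(ii) it does not change $L_l$ for $l\ge i$. So we may perform these twists in the order $i=1,\dots,n$, and apply Lemma \ref{twist} each time.
\end{proof}

\begin{examp}
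For $\mathbb P^1\times\mathbb P^1$ take $u_1=(1,-1,0,0)$ and $u_2=(0,0,1,-1)$. Then $L_1$ is spanned by $e_3$ and $e_4$, and $L_2=0$. The linear family consists of the Hirzebruch surfaces. In the same way, products of two projective spaces give the projectivized sums of line bundles in Kleinschmidt's list.
\end{examp}

\subsection{Adjoint polytopes}\label{adjoint}

We now move the facets inwards. This is the toric minimal model program with scaling, whose first step is the nef value morphism. The polytope $\widehat Q$ below and its top face are the mountain and the core of \cite{DHNP}. The decrease of the weight in Lemma \ref{sweep} is Reid's observation that the volume of the shed drops \cite{Re}. The point reached by taking cores repeatedly was used in \cite{FOOO}. We give direct proofs of what we need.

Let $N$ be a lattice of rank $d\ge1$. Let $w_j\in N$, $j\in J$, be finitely many nonzero vectors, not necessarily primitive, and let $\psi_j$ be real numbers that are linearly independent over $\Q$. For $p\in N_\R^*$ put
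$$s_j(p)=\psi_j-\langle p,w_j\rangle,\qquad Q(t)=\{p:\ s_j(p)\ge t\text{ for all }j\in J\}.$$
We call $Q(t_0)$ \emph{admissible} if it is nonempty and bounded, and if at each of its points the vectors $w_j$ with $s_j=t_0$ are linearly independent. A vertex is then labelled by the $d$-element set $\sigma$ of its tight indices. The \emph{weight} of $Q(t_0)$ is the sum of $|\det(w_j:j\in\sigma)|$ over the vertices.

\begin{lemma}\label{sweep}
Let $Q(t_0)$ be admissible of weight at most $W$, with $t_0\ge0$, and let $\tau=\max\{t:Q(t)\ne\emptyset\}$. Then $\tau>t_0$, and there are a subset $I\subset J$ and a finite set $R\subset\Z^J$ with the following properties.
\begin{enumerate}
\item[(a)] Every $\beta\in R$ satisfies $\sum\beta_jw_j=0$ and $|\beta|\le W$. The constant function $\sum\beta_js_j$ has its value in $[0,W\tau]$.
\item[(b)] For $j\in I$ we have $s_j=\tau$ on $Q(\tau)$. The lattice $N'=N\cap\spn(w_j:j\in I)$ has rank $\#I-1\ge1$. The $w_j$ with $j\in I$ satisfy a relation with positive integer coefficients of sum at most $W$, and any $\#I-1$ of them generate a sublattice of index at most $W$ in $N'$.
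\item[(c)] The affine span of $Q(\tau)$ is a translate of $N'^{\perp}$. If $N'\ne N$, then the functions $s_j$ with $w_j\notin N'$ restrict on this span to a system of the same kind for $N/N'$, and $Q(\tau)$ is its polytope at time $\tau$. It is admissible of weight at most $W$.
\item[(d)] For each vertex $\sigma$ of $Q(t_0)$ there is a vertex $\sigma'$ of $Q(\tau)$, labelled as in (c), such that
$$\R^\sigma\subset\R^{\sigma'}+\R^I+\spn R .$$
Here $\sigma'=\emptyset$ if $N'=N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the polytope
$$\widehat Q=\{(p,t):\ t\ge t_0,\ s_j(p)\ge t\text{ for all }j\in J\}.$$
Let $T$ be the set of indices with $s_j(p)=t$ at some point $(p,t)$. The vectors $(w_j,1)$, $j\in T$, are linearly independent, because a rational relation among them would give a rational relation among the $\psi_j$. Together with admissibility, this shows that the tight inequalities at every point of $\widehat Q$ are linearly independent. So $\widehat Q$ is simple of dimension $d+1$, and $\tau>t_0$.

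We regard $t$ as the height. On an edge that is not horizontal, $d$ indices are tight. Give the edge the weight $|\det|$ of the corresponding vectors $w_j$. From each vertex $\sigma$ of the bottom face $Q(t_0)$ exactly one edge ascends, and the total weight of these edges is at most $W$.

At a vertex of height $t_1>t_0$, the tight set $T$ has $d+1$ elements. Cramer's rule gives a relation $\sum_{j\in T}\beta_jw_j=0$ with
$$|\beta_j|=|\det(w_l:l\in T\setminus\{j\})|.$$
The sum $b=\sum\beta_j$ is, up to sign, the determinant of the vectors $(w_j,1)$. So we can choose the sign of $\beta$ to make $b\ge1$. Let $R$ be the set of the vectors $\beta$ obtained in this way. The function $\sum\beta_js_j$ is constant, with value $bt_1$. Therefore
\begin{equation}\label{height}
\sum_{j\in T}\beta_j\bigl(s_j(p)-t\bigr)=b\,(t_1-t)\qquad\text{for all }(p,t).
\end{equation}
By (\ref{height}), the edge on which $T\setminus\{j\}$ stays tight descends if $\beta_j>0$, ascends if $\beta_j<0$, and is horizontal if $\beta_j=0$. In the first two cases its weight is $|\beta_j|$. So at this vertex the weight arriving from below exceeds the weight leaving upwards by $b$.

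It follows that the edges crossing any given height have total weight at most $W$, and that the sum of the numbers $b$ over all vertices above the bottom is at most $W$. In particular $|\beta|\le W$ and $0<bt_1\le W\tau$. This is (a).

At a vertex of the top face no edge ascends, so $\beta\ge0$. By (\ref{height}), the top face is the face on which all indices in the support of $\beta$ are tight. Since $\widehat Q$ is simple, this support is the same for all top vertices. Call it $I$. The top face has dimension $d+1-\#I$. Because the $(w_j,1)$ are independent, $\beta$ is the only relation, up to scale, among the $w_j$ that are tight at any given point of the top face. Hence $N'$ has rank $\#I-1$, which is positive since the $w_j$ are nonzero. For the same reason, the tight vectors with index outside $I$ are independent modulo $N'$. A top vertex has tight set $I\cup\sigma'$, with $\sigma'$ disjoint from $I$, and for $j\in I$
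$$\beta_j=\Bigl[N':\textstyle\sum_{l\in I\setminus\{j\}}\Z w_l\Bigr]\cdot\bigl|\det\nolimits_{N/N'}(w_l:l\in\sigma')\bigr| .$$
Both factors are at most $b$. This gives (b), and summing over the top vertices gives the bound on the weight in (c).

The affine span of $Q(\tau)$ is defined by the equations $s_j=\tau$, $j\in I$. Since $\tau=\sum\beta_j\psi_j/b$, it contains a point $p_0$ whose coordinates are rational combinations of the $\psi_j$ with $j\in I$. Take $p_0$ as the origin. The new constants $s_j(p_0)$, for $w_j\notin N'$, are again linearly independent over $\Q$. The functions $s_j$ with $w_j\in N'$ are constant on the affine span, so their inequalities can be dropped. This completes (c).

For (d), start at the bottom vertex $\sigma$ and follow ascending edges as long as possible. The path ends at a top vertex $I\cup\sigma'$. The first vertex above the bottom has a tight set containing $\sigma$. When the path leaves a vertex $T$ along the edge $T\setminus\{j\}$, we have $\beta_j\ne0$, so $\R^T\subset\R^{T\setminus\{j\}}+\R\beta$. The set $T\setminus\{j\}$ is tight at the next vertex. Now (d) follows by induction along the path.
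\end{proof}

\begin{proposition}\label{tower}
Let $\Sigma$ be projective. After a change of basis of $\Z^n$, there are
\begin{itemize}
\item integers $0=n_0<n_1<\dots<n_k=n$ and real numbers $0<\tau_1<\dots<\tau_k$,
\item finite sets $G_1\subset\dots\subset G_k\subset\Z^m$, with real spans $Z_1\subset\dots\subset Z_k$ and $Z_0=0$,
\item a strictly convex vector $s\in\R^m$ with positive entries,
\end{itemize}
such that the following hold for $a=1,\dots,k$.
\begin{enumerate}
\item[(T1)] $|g|\le2^m$ for $g\in G_a$, and $\dim(Z_a\cap\R^\sigma)\ge n_a$ for every $\sigma$.
\item[(T2)] $u_i\in Z_a^\perp$ for $i>n_a$.
\item[(T3)] $|g\cdot u_i|\le4^m$ for $g\in G_a$ and $n_{a-1}<i\le n_a$.
\item[(T4)] $|g\cdot s|\le2^m\tau_a$ for $g\in G_a$, and $s_j\ge\tau_a$ whenever $e_j\notin Z_{a-1}$.
\end{enumerate}
\end{proposition}

Before the proof we note what (T1) and (T2) mean. Put $E_a=\spn(f_1,\dots,f_{n_a})$. By (T2), $V$ maps $Z_a$ into $E_a$. It is injective on $\R^\sigma$, so by (T1) it maps $Z_a\cap\R^\sigma$ onto $E_a$. That is,
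\begin{equation}\label{coords}
x^\sigma\in Z_a\qquad\text{for all }x\in E_a\text{ and all }\sigma .
\end{equation}
If $\delta\in Z_a^\perp$, then every linear piece of $\wt\delta$ vanishes on $E_a$. Hence
\begin{equation}\label{invariant}
\text{every }\delta\in Z_a^\perp\text{ is invariant under }E_a .
\end{equation}

\begin{proof}[Proof of Proposition \ref{tower}]
Choose a strictly convex $\psi$ whose entries are linearly independent over $\Q$, and put $s_j(p)=\psi_j-\langle p,v_j\rangle$. Then $P_\psi=Q(0)$ is admissible. Its weight is its number of vertices, because $\Sigma$ is regular, so it is at most $W=2^m$.

Apply Lemma \ref{sweep}, then apply it again to the system in (c), and continue until a point $p^*$ remains. We obtain saturated sublattices $0=N_0\subset N_1\subset\dots\subset N_k=\Z^n$ of strictly increasing ranks $n_a$, times $0<\tau_1<\dots<\tau_k$, index sets $I_a$, and sets $R_a\subset\Z^m$. Stage $a$ takes place in $\Z^n/N_{a-1}$ and involves exactly the indices $j$ with $v_j\notin N_{a-1}$. Put $s=(s_j(p^*))_j$. It differs from $\psi$ by a linear function, so it is strictly convex. Put
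$$G_a=R_1\cup\dots\cup R_a\cup\{e_j:\ j\in I_1\cup\dots\cup I_a\}.$$

The bound on $|g|$ in (T1) is part (a) of Lemma \ref{sweep}. Applying (d) at the first $a$ stages gives $\R^\sigma\subset\R^{\sigma'}+Z_a$ for a set $\sigma'$ with $n-n_a$ elements. So the image of $\R^\sigma$ in $\R^m/Z_a$ has dimension at most $n-n_a$, which completes (T1).

Next we choose the basis. Fix $j_0\in I_a$. Evaluation at the $v_j$, $j\in I_a\setminus\{j_0\}$, embeds the dual lattice of $N_a/N_{a-1}$ in $\Z^{I_a\setminus\{j_0\}}$, with index at most $W$ by (b). The Hermite normal form gives a basis of this dual lattice whose values at these vectors lie in $[0,W]$. By the positive relation in (b), its values at $v_{j_0}$ are at most $W^2$ in absolute value. Extend these functionals to integral functionals on $\Z^n$, which is possible because $N_a$ is saturated, and number them by $n_{a-1}<i\le n_a$. Taken together for all $a$, they form a basis of the dual of $\Z^n$, and we use them as coordinates. Then $N_a$ spans $E_a$.

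We have $V\beta\in N_{a-1}$ for $\beta\in R_a$, and $v_j\in N_a$ for $j\in I_a$. This gives (T2). It also shows that for $n_{a-1}<i\le n_a$, the only elements of $G_a$ that need not be orthogonal to $u_i$ are the $e_j$ with $j\in I_a$. For these $|e_j\cdot u_i|\le W^2$, which gives (T3).

The point $p^*$ lies in the final polytope of every stage. So the first half of (T4) follows from (a) and (b), and $s_j\ge\tau_a$ whenever $v_j\notin N_{a-1}$. In particular all $s_j$ are positive. If $v_j\in N_{a-1}$, choose $\sigma\ni j$. Then $e_j=v_j^\sigma\in Z_{a-1}$ by (\ref{coords}). This proves the second half of (T4).
\end{proof}

\subsection{The classification}\label{class}

By (T3), a row $u_i$ with $n_{a-1}<i\le n_a$ is bounded modulo $Z_a^\perp$. Subtracting an arbitrary element of $Z_a^\perp$ could destroy projectivity, so more is needed. Let
$$D_a=\{\delta\in Z_a^\perp:\ \delta\text{ is convex}\}.$$
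We will show that $u_i$ is bounded modulo the span of $D_a$.

In the next two lemmas we fix $a$. We assume (T1)--(T3) for all indices and (T4) for the index $a$, with $s$ strictly convex and positive. We also assume that
\begin{equation}\label{induction}
|u_l|\le h\qquad\text{for all }l>n_a ,
\end{equation}
where $h\ge2$.

\begin{lemma}\label{near}
The cone $D_a$ is generated by integer vectors of norm $\bd h$. If $z\in\R^m$ is strictly convex, has nonnegative entries, and satisfies $|g\cdot z|\le r$ for all $g\in G_a$, where $r>0$, then
$$\dist(z,D_a)/r\bd h .$$
\end{lemma}

\begin{proof}
By Lemma \ref{lp}(iii) and (T1), we can write $z=\delta+\varepsilon$ with $\delta\in Z_a^\perp$ and $|\varepsilon|/r\bd 2$. If $a=k$, then $Z_a=\R^m$ by (T1), so $D_a=0$ and $\delta=0$, and we are done.

Let $a<k$, and let $\overline V$ be the matrix with rows $u_l$, $l>n_a$. Thus $\overline Vc=\overline Vc'$ if and only if $Vc-Vc'\in E_a$. For each $\sigma$ consider the cone
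$$\Gamma_\sigma=\{(c,c')\in\R^m\times\R^\sigma:\ c\ge0,\ c'\ge0,\ \overline Vc=\overline Vc'\}.$$
We claim that $\eta\in Z_a^\perp$ is convex if and only if
\begin{equation}\label{test}
\eta\cdot c'\le\eta\cdot c\qquad\text{for all $\sigma$ and all }(c,c')\in\Gamma_\sigma .
\end{equation}
If $\eta$ is convex, then (\ref{invariant}) gives $\eta\cdot c'=\wt\eta(Vc')=\wt\eta(Vc)\le\eta\cdot c$. Conversely, (\ref{test}) gives $\wt\eta(x)=\min\{\eta\cdot c:\ c\ge0,\ Vc=x\}$, which is a convex function of $x$. This proves the claim.

By (\ref{induction}) and Lemma \ref{lp}(i), each $\Gamma_\sigma$ has integral generators of norm $\bd h$. It suffices to impose (\ref{test}) for these. So $D_a$ is defined by equations and inequalities with integer coefficients $\bd h$, and the first assertion follows from Lemma \ref{lp}(i).

Now let $(c,c')$ be one of these generators, and consider the linear program
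$$\min\{z\cdot c'':\ c''\ge0,\ \overline Vc''=\overline Vc\}.$$
It is feasible, and bounded below by $0$. Let $c''$ be an optimal vertex. Then $|c''|\bd h$ by Lemma \ref{lp}(ii). By duality, there is a vector $q$ in the row space of $\overline V$ with $q\le z$, and with equality on the support of $c''$. The linear function $\wt q$ is a point of $P_z$ at which all indices of this support are tight. So the support of $c''$ is a face of $K$. By (\ref{invariant}),
$$\delta\cdot c'=\wt\delta(Vc')=\wt\delta(Vc'')=\delta\cdot c''.$$
Since $z\cdot c''\le z\cdot c$, we obtain
$$\delta\cdot(c'-c)=z\cdot(c''-c)-\varepsilon\cdot(c''-c)\le m\,|\varepsilon|\,(|c|+|c''|).$$
Thus $\delta$ satisfies the equations of $D_a$, and it violates each defining inequality by at most $r$ times a quantity $\bd h$. Lemma \ref{lp}(iii) gives $\dist(\delta,D_a)/r\bd h$, and the same bound follows for $z$.
\end{proof}

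\begin{lemma}\label{row}
For $n_{a-1}<i\le n_a$ there is an integer vector $\delta_i\in\spn D_a$ with $|u_i-\delta_i|\bd h$.
\end{lemma}

\begin{proof}
By (T3) and Lemma \ref{lp}(iii), there are $u'\in\R^m$ and $H\ge1$ with
$$u_i-u'\in Z_a^\perp,\qquad |u'|\le H\bd2 .$$
If $e_j\in Z_{a-1}$, then $u'_j=e_j\cdot u_i=0$ by (T2). Otherwise $s_j\ge\tau_a$ by (T4). So, with $\lambda=\tau_a/H$, we have $\lambda u'\le s$ in every entry.

Let $x\in E_a$, and let $\sigma$ be such that $x$ lies in the cone of $\sigma$. Then $x^\sigma\ge0$, and $x^\sigma\in Z_a$ by (\ref{coords}). Hence
$$\lambda\,\wt u_i(x)=\lambda\,u_i\cdot x^\sigma=\lambda\,u'\cdot x^\sigma\le s\cdot x^\sigma=\wt s(x).$$
The function $\wt s$ is sublinear. By the Hahn--Banach theorem, the restriction of $\lambda\wt u_i$ to $E_a$ extends to a linear function on $\R^n$ that is at most $\wt s$. In other words, there is a real combination $q$ of the rows $u_l$, $l>n_a$, such that
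$$s'=s-\lambda u_i-q$$
has nonnegative entries. The vector $s'$ is strictly convex, since it differs from $s$ by a linear function. By (T2) we have $q\in D_a$.

By (T3) and (T4), both $s$ and $s'$ satisfy the hypothesis of Lemma \ref{near} with $r=(2^m+4^m)\tau_a$. Since $\lambda u_i=s-s'-q$, it follows that
$$\dist(u_i,\spn D_a)\le\frac H{\tau_a}\bigl(\dist(s,D_a)+\dist(s',D_a)\bigr)\bd h .$$
Note that $\tau_a$, over which we have no control, has cancelled.

By Lemma \ref{near}, $\spn D_a$ has a basis of integer vectors of norm $\bd h$. Write the point of $\spn D_a$ nearest to $u_i$ in this basis, and round its coefficients to integers. This gives $\delta_i$.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\Sigma$ be a projective regular fan of dimension $n$ with $m$ rays. After a change of basis of $\Z^n$, a sequence of at most $n$ twists transforms $\Sigma$ into a projective regular fan $\Sigma^0$, with the same complex, whose ray generators have entries of absolute value at most $2^{m^{Cn}}$. Moreover $\Sigma$ belongs to the linear family of $\Sigma^0$.
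\end{theorem}

\begin{proof}
Take the basis and the data of Proposition \ref{tower}. We treat $a=k,k-1,\dots,1$ in this order. The sets $G_a$ and the numbers $n_a$, $\tau_a$ stay fixed, while the fan and the vector $s$ change. At the beginning of step $a$ we will have:
\begin{itemize}
\item the current fan satisfies (T1)--(T3) for all indices;
\item the current vector $s$ is positive, strictly convex for the current fan, and satisfies (T4) for all indices $\le a$;
\item (\ref{induction}) holds with a bound $h=h_a$.
\end{itemize}
For $a=k$ this is true with $h_k=2$.

In step $a$, take the vectors $\delta_i$, $n_{a-1}<i\le n_a$, given by Lemma \ref{row}. Write $\delta_i=\eta'-\eta''$ with $\eta',\eta''\in D_a$. Let $\eta_i$ be obtained from $\eta'+\eta''$ by subtracting one of its linear pieces, regarded as a vector in the row space of $V$. That piece vanishes on $E_a$, so it lies in $Z_a^\perp$ by (T2). Therefore
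$$\eta_i\ge0,\qquad \eta_i\pm\delta_i\in D_a .$$

By (\ref{invariant}), we may twist by $-\delta_i$ in the direction $f_i\in E_a$. This replaces $u_i$ by $u_i-\delta_i$ and leaves the other rows unchanged. By Lemma \ref{twist}(ii), the vectors of $D_a$ define the same functions after the twist. So we can do this for each $i$ with $n_{a-1}<i\le n_a$ in turn. Each time we replace $s$ by $s+\kappa\eta_i$ with $\kappa$ large, which is strictly convex for the new fan by Lemma \ref{twist}(iii).

Condition (T1) involves only $K$ and the sets $G_b$. Conditions (T2) and (T3) involve a changed row $u_i$ only through its products with elements of $Z_a$. These are unchanged, because $\delta_i\in Z_a^\perp$. Condition (T4) persists for the indices $\le a$, because $\eta_i\in Z_a^\perp$ and $\eta_i\ge0$. Finally, all rows $u_l$ with $l>n_{a-1}$ now have norm at most $h_{a-1}=h_a^{m^C}$, where $C$ is absolute.

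After $k\le n$ steps we reach a projective regular fan $\Sigma^0$ whose entries are bounded by $h_0\le2^{m^{Cn}}$.

At the beginning of step $a$, the vectors $\delta_i$ of that step lie in $\spn D_a$, which by (\ref{invariant}) is contained in the space $L_{n_a}$ of the current fan. All twists from then on have their directions in $E_a$, so they do not change $L_{n_a}$. Thus $\delta_i\in L_{n_a}(\Sigma^0)\subset L_i(\Sigma^0)$. Each row was changed only once, so the $i$-th row of $\Sigma$ is the $i$-th row of $\Sigma^0$ plus $\delta_i$.
\end{proof}

\begin{corollary}\label{list}
For all $n$ and $m$ one can compute finitely many linear families whose members are, up to isomorphism, exactly the $n$-dimensional projective toric manifolds with $m$ rays.
\end{corollary}

\begin{proof}
There are finitely many pairs consisting of a complex on $m$ vertices and a matrix within the bound of Theorem \ref{main}. Linear programming decides which of them are projective regular fans, and computes the spaces $L_i$ of those that are. Apply Theorem \ref{main} and Proposition \ref{family}.
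\end{proof}

Fujino and Sato \cite{FS} found projective toric manifolds of large Picard number on which every nontrivial nef line bundle is big. Such manifolds never come in infinite families.

\begin{corollary}
For given dimension and Picard number, there are only finitely many projective toric manifolds on which every nontrivial nef line bundle is big.
\end{corollary}

\begin{proof}
Let $y\in\Z^n$ be nonzero. The convex vectors invariant under $y$ form a rational polyhedral cone. Its integral points are nef divisors whose polytopes lie in $y^\perp$, so they are not big. By hypothesis they are linear functions. So every twist of such a fan is a lattice automorphism, and the fan is isomorphic to the fan $\Sigma^0$ of Theorem \ref{main}.
\end{proof}

\section{Small Delzant polytopes}\label{poly}

We now turn to Problem \ref{q2}. The face lattice of a simple $n$-polytope with $m$ facets is recorded by the simplicial complex $K$ on $\{1,\dots,m\}$ whose faces are the sets of facets with a common point. The normal fans of Delzant polytopes are exactly the projective regular fans \cite[\S2.4]{Oda}. So the polytope has a Delzant realization if and only if $K$ is the complex of such a fan.

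\begin{theorem}\label{small}
There is an absolute constant $C$ such that every $n$-dimensional Delzant polytope with $m$ facets is combinatorially equivalent to a Delzant polytope
$$\{p:\ \langle p,v_j\rangle\le\psi_j,\ j=1,\dots,m\}$$
for which the entries of the primitive normals $v_j$, the numbers $\psi_j$ and the coordinates of the vertices are integers of absolute value at most $2^{m^{Cn}}$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to the normal fan, and let $h\ge 2$ bound the entries of the resulting fan $\Sigma^0$. Its cones are regular, so the vectors $v_j^\sigma$ are integral, with norm $\bd h$ by Cramer's rule. Since $\Sigma^0$ is projective, the system
$$\psi_j-\psi\cdot v_j^\sigma\ge1\qquad\text{for all $\sigma$ and all }j\notin\sigma$$
has a real solution. Take the solution given by Lemma \ref{lp}(ii) and clear its denominator. We get an integral strictly convex $\psi$ with $|\psi|\bd h$. The polytope $P_\psi$ is Delzant, with normal fan $\Sigma^0$. Each of its vertices solves a unimodular linear system with coefficients $\bd h$, so its coordinates are $\bd h$.
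\end{proof}

\begin{corollary}\label{decide}
There is an algorithm that decides, for a given finite simplicial complex $K$, whether $K$ is the complex of a Delzant polytope. For complexes of any fixed dimension the problem lies in NP.
\end{corollary}

\begin{proof}
Let $K$ have $m$ vertices. We may assume that all its maximal faces have $n$ elements, and that each face with $n-1$ elements lies in exactly two of them, since otherwise the answer is negative. A \emph{certificate} consists of an integer $n\times m$ matrix $V$ and a vector $\psi\in\Z^m$ such that
\begin{itemize}
\item $\det(v_j:j\in\sigma)=\pm1$ for every maximal face $\sigma$;
\item $\psi\cdot v_j^\sigma<\psi_j$ for every $\sigma$ and every $j\notin\sigma$.
\end{itemize}
These conditions can be checked in polynomial time.

Suppose that they hold. Then each $\sigma$ gives an integral simple vertex of the polyhedron $P_\psi$, with tight set exactly $\sigma$. An edge at this vertex corresponds to a subset of $\sigma$ with $n-1$ elements, and it ends at the vertex given by the other maximal face containing that subset. The graph of vertices and bounded edges of a pointed polyhedron is connected. So all vertices arise in this way, and there are no unbounded edges. Hence $P_\psi$ is a Delzant polytope with complex $K$.

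Conversely, if $K$ has a Delzant realization, then by Theorem \ref{small} it has a certificate whose entries have $O(m^{Cn})$ binary digits. There are finitely many candidates, and for fixed $n$ their length is polynomial in $m$.
\end{proof}

The input need not be known to be polytopal, or even to be a sphere.

\section{Final remarks and conjectures}

\subsection{The role of the hypotheses}

Smoothness bounds the initial weight in Lemma \ref{sweep}. Moving all facets at the same speed, which is the direction of the canonical class, makes the weight decrease. Projectivity is needed to start this process, and it is used again in Lemmas \ref{near} and \ref{row}. The proof says nothing about complete regular fans that are not projective.

\subsection{The size of the bound}

We have made no attempt to optimize $C$, and the families of Corollary \ref{list} may overlap. The factor $n$ in the exponent $m^{Cn}$ comes only from the induction in Theorem \ref{main}, where the bound for one block of rows is used to estimate the next. The estimates in Proposition \ref{tower} have no such loss. This suggests the following.

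\begin{con}
Theorem \ref{small} holds with the bound $2^{m^C}$, for an absolute constant $C$.
\end{con}

This would place Problem \ref{q2} in NP with the dimension as part of the input.

\end{document}
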